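\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\intt}{\operatorname{int}}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}

\begin{document}

\title[Symbolic rigidity of piecewise expanding maps]{Symbolic rigidity of piecewise expanding maps in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension at least two, we show that a generic $C^\infty$ piecewise expanding map is determined by its symbolic dynamics. Every isomorphism between its subshift and the subshift of any other $C^\infty$ piecewise expanding map, in any dimension, is induced by a $C^\infty$ diffeomorphism between open dense sets. Thus the subshift determines the dimension of the phase space, and the absolutely continuous invariant measures together with their Lyapunov exponents. It follows that the topological class of a generic map has infinite codimension, and that all its deformations are trivial.
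\end{abstract}

\maketitle

\section{Introduction}

The {\it subshift} of a piecewise expanding map records the orders in which orbits can visit the pieces. It does not change along a {\it deformation}, that is, along a family of topologically conjugate maps. How much of the geometry of a map can be changed while its subshift is kept fixed? This question underlies both the classification of such maps and the study of their bifurcations.

In dimension one the answer is: almost all of it. The subshift is described by finitely many kneading sequences \cite{MT}, and each of them imposes a single condition. For piecewise expanding unimodal maps, Baladi and Smania \cite{BS} identified this condition as the vanishing of a linear functional, and integrated the vectors in its kernel, the horizontal directions, to deformations. Topological classes are now known to be submanifolds of finite codimension for large classes of piecewise expanding interval maps \cite{GS} and of real analytic interval maps \cite{ALM}, \cite{CvS}. Smooth expanding maps of closed manifolds are even structurally stable, in every dimension \cite{Sh}.

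For a piecewise expanding map in dimension $n\ge2$, the singular set is a hypersurface, and horizontality becomes one condition at each of its points. A count of parameters still suggests that deformations abound, since the constraint is a function of $n-1$ variables and the unknown is a function of $n$ variables. We show that the opposite is true.

Our main result, Theorem~\ref{main} (Section~5), concerns a residual set of $C^\infty$ piecewise expanding maps $f$ in dimension $n\ge 2$. Let $g$ be {\it any} $C^\infty$ piecewise expanding map whose subshift is isomorphic to that of $f$. Then $g$ also acts in dimension $n$, and the isomorphism comes from a $C^\infty$ conjugacy, defined on an open dense set of full measure. The map $g$ need not be generic, close to $f$, or have the same number of pieces. We do not assume that the isomorphism induces a continuous map between the phase spaces, or that any periodic data agree. See Section~2 for the definitions.

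Theorem~\ref{same} (Section~6) treats the case in which $f$ and $g$ have the same itineraries, and gives a global diffeomorphism when $f$ is exact. Its corollaries show that, in contrast with \cite{BS}, a generic map has only trivial deformations and a topological class of infinite codimension.

The rigidity theorems for expanding maps closest to ours start from a topological conjugacy and assume in addition that it is absolutely continuous or that it preserves periodic data. See Shub and Sullivan \cite{SS} on the circle, and Gogolev and Rodriguez Hertz \cite{GRH} in higher dimensions. That a coincidence of orbits can turn multipliers into topological invariants goes back to Palis \cite{P}. A purely symbolic rigidity theorem was proved for polygonal billiards by Duchin, Erlandsson, Leininger and Sadanand \cite{DELS}. There the systems depend on finitely many parameters, and the methods are quite different.

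The proof has three steps. For generic $f$, images of the singular set come extremely close to a periodic point. Magnified by the dynamics, they approximate every leaf of a smooth foliation, which can therefore be read from the subshift (Section~3). For $g$ the same magnification produces algebraic hypersurfaces of bounded degree, because a contraction has a polynomial normal form \cite{St} (Section~5). Finally, a correspondence which sends $n+1$ foliations in general position to such hypersurfaces must be smooth on some open set (Section~4).

The last step is modelled on the topological rigidity of webs \cite{DJ}, where one starts from a homeomorphism between two smooth webs. Here neither the homeomorphism nor the second web is given. The averaging argument which takes us from bounded variation to smoothness comes from the regularity theory of functional equations \cite{J}.

Some genericity is necessary, since a product of interval maps inherits the deformations of its factors. Our residual set is defined by conditions of Liouville type. We do not know whether the conclusion holds on an open dense set, or for almost every parameter in a typical family.

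\section{Preliminaries}

Manifolds are connected, complete Riemannian and without boundary, and {\it smooth} means $C^\infty$. Let $M$ have dimension $n\ge1$. A {\it cell} is the image of a compact convex polytope of $\R^n$, with nonempty interior, under a smooth embedding into $M$ of a neighborhood of the polytope. Let $\PP=(P_1,\dots,P_q)$ be pairwise disjoint interiors of cells, and set
$$X=\bigcup_i\overline P_i,\qquad \partial\PP=\bigcup_i\partial P_i .$$
The set $X$ may be a closed manifold, or a compact domain such as a cube.

A {\it piecewise expanding map} $f$ is a collection of smooth maps $f_i\colon\overline P_i\to\intt X$ such that, for some $\lambda>1$,
$$d(f_i(x),f_i(y))\ge\lambda\, d(x,y)\quad\mbox{for all } x,y\in\overline P_i .$$
We write $f(x)=f_i(x)$ for $x\in P_i$. These maps form an open subset $\EE(\PP)$ of $\prod_iC^\infty(\overline P_i,M)$, so $\EE(\PP)$ is a second countable Baire space.

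For a word $w=i_0\dots i_{m-1}$ of length $|w|=m$, let
$$P_w=\{x\colon\ f^k(x)\in P_{i_k}\mbox{ for }0\le k<m\},\qquad f_w=f_{i_{m-1}}\circ\dots\circ f_{i_0}.$$
The {\it cylinder} $P_w$ is open and has diameter $O(\lambda^{-m})$. The map $f_w$ is injective on it, and the ratio of its Jacobians at two points of $P_w$ is bounded independently of $w$.

We extend each $f_i$ to an embedding of a neighborhood of $\overline P_i$, keeping the same notation. After decreasing $\lambda>1$, there is $r_0>0$ such that balls of radius at most $r_0$ centered in $X$ are convex, and such that $f_w^{-1}$ is defined and $\lambda^{-m}$-Lipschitz on $B(f_w(x),r_0)$ for every $x\in\overline P_w$. Its derivatives up to order $r$ are bounded there by $C_r^{m+1}$.

A {\it branch} of length $m$ is the restriction of some $f_w^{-1}$, $|w|=m$, to an open subset of $f_w(P_w)$. The identity is a branch of length zero. We say that $V$ {\it covers} $W$ if a branch of positive length maps $W$ into $V$. A {\it core} is a ball $A\subset X$, of radius less than $r_0$, which is covered by each of its nonempty open subsets.

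The {\it subshift} $\Omega_f\subset\{1,\dots,q\}^{\mathbb N}$ consists of the sequences all of whose prefixes have nonempty cylinders. It is compact and invariant under the shift $\sigma$. The coding map $\pi_f\colon\Omega_f\to X$ sends a sequence to the only point in the closures of all these cylinders. It is continuous, and
$$\pi_f(\omega)\in\overline P_{\omega_0},\qquad f_{\omega_0}(\pi_f(\omega))=\pi_f(\sigma\omega).$$
Let $X_f$ be the set of points whose orbit never meets $\partial\PP$. It is a dense $G_\delta$ of full measure in $X$. The itinerary map $\kappa_f\colon X_f\to\Omega_f$ is continuous and $\pi_f\circ\kappa_f$ is the identity. So $\kappa_f$ is a homeomorphism onto its image. This image is dense, and it is a $G_\delta$ because it is completely metrizable. Periodic points and their preimages are always understood to lie in $X_f$.

A {\it chain} is a finite sequence of pairs $(x_k,i_k)$, $0\le k\le m$, with $x_k\in\overline P_{i_k}$ and $f_{i_k}(x_k)=x_{k+1}$ for $k<m$. It is {\it closed} if also $f_{i_m}(x_m)=x_0$. A term is a {\it boundary term} if $x_k\in\partial P_{i_k}$. We call $f$ {\it transverse} if no chain has more than $n$ boundary terms.

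The next two propositions adapt known arguments, the first from Cowieson \cite{Co} and the second from the growth lemmas of Chernov \cite{Ch}. We prove them in the form that we need.

\begin{pro}\label{transverse}
The transverse maps contain a residual subset of $\EE(\PP)$.
\end{pro}

\begin{proof}
Fix indices $i_0,\dots,i_m$ and an open face of each $\overline P_{i_k}$, counting the interior as a face. Let $e$ be the sum of their codimensions. The tuples $(x_k)$ in these faces for which the pairs $(x_k,i_k)$ are distinct form a manifold of dimension $(m+1)n-e$. Chains are defined by $mn$ equations, and closed chains by $(m+1)n$ equations. The values $f_{i_k}(x_k)$ can be perturbed independently. So the usual multijet transversality argument \cite[Ch.~II, \S4]{GG} gives a residual set on which all these equations hold transversally. For a map in this set, a chain with distinct terms has at most $n$ boundary terms, and a closed chain with distinct terms has none.

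If a chain has repeated terms, choose two equal terms at times $k<l$ with $l-k$ minimal. The terms from $k$ to $l-1$ form a closed chain with distinct terms. Deleting them leaves a shorter chain with the same number of boundary terms. We conclude by induction.
\end{proof}

\begin{pro}\label{growth}
Let $f$ be transverse.
\begin{itemize}
\item[A.] There is $\delta>0$ such that, for every small ball $V\subset X$, there is $m\ge 1$ with the following property. The cylinders $P_w$ of length $m$ for which $f_w(V\cap P_w)$ contains a ball of radius $\delta$ fill at least half the volume of $V$.
\item[B.] Every nonempty open subset of $X$ covers a core.
\item[C.] Periodic points are dense in every core $A$, and so are the preimages of each of them. Moreover, some $f^m$ maps $A$ diffeomorphically onto an open set which meets $\partial\PP$.
\end{itemize}
\end{pro}

\begin{proof}[Proof of Claim A]
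Let $S_m$ be the complement in $X$ of the cylinders of length $m$. A point of $P_i$ lies in no other cell. So a chain which starts at a given point $x$ and ends with a boundary term is determined by the indices of its boundary terms, and there are at most $q+\dots+q^n$ such chains. By compactness, every point of $S_m$ close enough to $x$ follows the indices of one of them until it hits $\partial\PP$. Hence, near $x$, the set $S_m$ lies in a number of smooth hypersurfaces which is bounded independently of $m$. So there are $K\ge1$, independent of $m$, and $\rho_m>0$ such that
\begin{equation}\label{tube}
\vol\{y\in B(x,t)\colon\ d(y,S_m)<\eta\}\le K\frac\eta t\vol B(x,t)
\end{equation}
for all $x\in X$, $t\le\rho_m$ and $\eta>0$.

Let $F=f^L$, with $L$ to be chosen. For $x\in V\cap P_w$ with $|w|=jL$, let $d_j(x)$ be the distance from $F^j(x)$ to the complement of $O_w=f_w(V\cap P_w)$. Set
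$$a_j(\epsilon)=\frac{\vol\{d_j<\epsilon\}}{\vol V},\qquad A_j=\sup_{\epsilon>0}\epsilon^{-1/2}a_j(\epsilon),$$
so that $A_0<\infty$. Let $\epsilon\le r_0$ and $\eta=\lambda^{-L}\epsilon$. If $d_{j+1}(x)<\epsilon$, then either $d_j(x)<\eta$, or
\begin{equation}\label{cut}
d_j(x)\ge\eta\quad\mbox{and}\quad d(F^j(x),S_L)<\eta .
\end{equation}

Let $t=2^k\eta\le\rho_L$, with $k\ge0$. Cover the points of $O_w$ whose distance to the complement is in $[t,2t)$ by balls of radius $t/2$, centered at such points, with bounded overlap. These balls lie in $O_w$, within $3t$ of the complement. By (\ref{tube}) and bounded distortion, the points satisfying (\ref{cut}) with $d_j\in[t,2t)$ have relative volume at most $C(\eta/t)a_j(3t)$. In the same way, those with $d_j\ge\rho_L$ have relative volume at most $C\eta/\rho_L$. Summing over $k$, we get
$$A_{j+1}\le C'\lambda^{-L/2}A_j+C(L),$$
with $C'$ independent of $L$, and both constants independent of $V$. Choose $L$ with $C'\lambda^{-L/2}\le1/2$. Then $A_j\le3C(L)$ for large $j$, and $\delta=(6C(L))^{-2}$ works.
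\end{proof}

\begin{proof}[Proof of Claim B]
Choose finitely many balls in $X$, of radius less than $r_0$, such that each ball of radius $\delta$ in $X$ contains one of them. By Claim A every nonempty open set covers one of them. Given $V$, there are therefore a nonempty open $V_1\subset V$ and one of these balls, $A$, which is covered by every nonempty open subset of $V_1$. Otherwise, shrinking $V$ finitely many times, we would obtain an open set which covers none of them.

Let $T$ be a branch with $T(A)\subset V_1$, and let $W\subset A$ be open and nonempty. A very small open subset of $T(W)$ covers $A$, necessarily by a branch longer than $T$. So $W$ covers $A$, and $A$ is a core.
\end{proof}

\begin{proof}[Proof of Claim C]
A branch from $A$ into a ball $W$ with $\overline W\subset A$ is a contraction, so it has a fixed point in $\overline W$. The density of preimages follows from the definition of a core. Finally, let $m\ge0$ be minimal such that $A$ is not contained in a cylinder of length $m+1$. The connected set $f^m(A)$ is in no $P_i$, so it meets $\partial\PP$.
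\end{proof}

\section{The function $u$ at a periodic point}

\subsection{Definition and relation with the inverse branch}

A word $w$ which is not a power of a shorter word is the itinerary of at most one periodic point $p$. This point exists for an open set of maps $f$, and depends continuously on $f$. Let $G=f_w^{-1}$, a contraction near $p$.

We call $p$ {\it simple} if the eigenvalues of $DG(p)$ of largest modulus are either one simple real eigenvalue $\mu$, or a pair $\mu,\bar\mu$ of simple eigenvalues such that $\mu/|\mu|$ is not a root of unity. We can change the derivative at one point of the orbit without changing the orbit. So, for a residual set of maps, all periodic points are simple.

Let $p$ be simple. Work in a chart, and let $\ell$ be a nonzero linear form with $\ell\circ DG(p)=\mu\ell$, real if $\mu$ is real. For a suitable Euclidean norm and a small ball $U$ around $p$, the map $G$ is a branch near $\overline U$, it sends $\overline U$ into $U$, and $\|DG\|<\theta$ on $\overline U$, where $\theta^2<|\mu|$. Define
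\begin{equation}\label{koenigs}
\phi(x)=\lim_{N\to\infty}\mu^{-N}\ell(G^N(x)-p),\qquad u=\operatorname{Re}\phi .
\end{equation}
We have $\|G^N-p\|_{C^r}=O(\theta^N)$ for each $r$, and $\ell(G(x)-p)-\mu\ell(x-p)$ vanishes to second order at $p$. So consecutive terms in (\ref{koenigs}) differ by $O(\theta^{2N}|\mu|^{-N})$ in $C^r(\overline U)$. Thus $\phi$ is smooth, $\phi\circ G=\mu\phi$ and $d\phi(p)=\ell$. Shrinking $U$, we assume that $u$ has no critical point in $\overline U$.

Let $\psi$ be a smooth real function near $p$ with $\psi(p)=0$. Write $d\psi(p)=\operatorname{Re}(a\ell)+\ell'$, where $\ell'$ belongs to the generalized eigenspaces of the smaller eigenvalues, and $a$ is real if $\mu$ is. The vectors $x_N=G^N(x)-p$ satisfy $x_{N+1}=DG(p)x_N+O(\theta^{2N})$, so $\ell'(x_N)=o(|\mu|^N)$. Since $\psi-\operatorname{Re}(a\phi)$ has differential $\ell'$ at $p$, we obtain
\begin{equation}\label{blowup}
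\psi\circ G^N=\operatorname{Re}(a\mu^N\phi)+o(|\mu|^N)\quad\mbox{uniformly on }\overline U .
\end{equation}

The construction of $u$ works, with the same $U$ and a continuous choice of $\ell$, for all maps in an open neighborhood $\NN$ of $f$, and $u\in C^1(\overline U)$ depends continuously on the map. For each $w$, we fix countably many such neighborhoods, with their data, which cover the set of maps for which $w$ defines a simple periodic point.

\subsection{The level sets of $u$ for a generic map}

The level sets of $u$ turn out to be limits of images of the singular set. It will be essential that the time $N$ spent near $p$ is much longer than the time $m$ needed to get there.

\begin{pro}\label{generic}
There is a residual set $\RR\subset\EE(\PP)$ of transverse maps with the following property. Let $f\in\RR$, and let $p$ be a periodic point in a core. Then $p$ is simple, and there are $U$, $G$, $u$ as above such that, for every $j\ge1$:
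\begin{itemize}
\item[A.] For every rational $c$ there are an index $i$, integers $m\ge0$ and $N\ge j(m+1)$, and a branch $T$ of length $m$ defined near $G^N(\overline U)$, such that $T\circ G^N$ maps one of the two sets
$$\{x\in\overline U\colon\ u(x)\ge c+1/j\},\qquad \{x\in\overline U\colon\ u(x)\le c-1/j\}$$
into $f_i(P_i)$, and the other into the complement of $f_i(\overline P_i)$.
\item[B.] There are times $0=m_0<m_1<\dots<m_n$ and a point $z$ in a cylinder of length $m_n$ such that each $f^{m_k}(z)$ lies in $U\cap B(p,1/j)$, and any $n$ of the covectors $d(u\circ f^{m_k})(z)$ are independent.
\end{itemize}
\end{pro}

For each of the chosen neighborhoods $\NN$, each $j$ and each $c$, the conditions in A and B define open subsets of $\NN$. We let $\RR$ be the set of transverse maps whose periodic points are all simple, and which lie on the boundary of none of these countably many open sets. It is residual.

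It now suffices to take $f\in\RR\cap\NN$, with $p$ in a core $A$, and to obtain each condition by an arbitrarily small perturbation of $f$. Let $K$ be the union of the sets $f^k(G(\overline U))$, $0\le k<|w|$. It is compact and disjoint from $\partial\PP$. Perturbations supported away from $K$ do not change $G$ or $u$.

\begin{proof}[Proof of Claim A]
We perturb three times, each time calling the new map $f$.

By Proposition~\ref{growth}.C, the preimages of $p$ accumulate at a point $y_0\in\partial\PP$. Take a preimage $x_0$ very close to $y_0$, with orbit $x_0,\dots,x_l=p$, where $x_k\in P_{i_k}$. Let $\varphi_t$, $0\le t\le1$, be an isotopy which starts at the identity, stays $C^\infty$ close to it, and has $\varphi_1(x_0)=y_0$. Consider the first $t$ at which $\varphi_t(x_k)\in\partial P_{i_k}$ for some $k$, and take the largest such $k$. Replace each $f_i$ by the restriction to $\overline P_i$ of $\varphi_t\circ f_i\circ\varphi_t^{-1}$. The periodic orbit stays away from $\partial\PP$ and keeps its eigenvalues. We now have an index $i$ and a point $y\in\partial P_i$ such that $z=f_i(y)$ is a preimage of $p$. Let $T$ be a branch near $p$ with $T(p)=z$, and let $m$ be its length.

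The remaining perturbations change only $f_i$, in a small neighborhood of $y$. This neighborhood avoids $K$ and a neighborhood of the orbit of $z$. So $G$, $u$ and the germ of $T$ are unaffected.

Precomposing $f_i$ with a diffeomorphism close to the identity, we arrange that the point $y$ with $f_i(y)=z$ lies in an open face of codimension one. Near $z$ we then have
$$f_i(P_i)=\{\zeta>0\},\qquad f_i(\overline P_i)=\{\zeta\ge0\},$$
for a smooth function $\zeta$ with $d\zeta\ne0$. The same perturbation can tilt the image of this face. So we may assume that the coefficient $a$ in (\ref{blowup}), for $\psi=\zeta\circ T$, is nonzero. Since $p$ is simple, $a\mu^N/|a\mu^N|$ tends to $1$ or to $-1$ along a sequence of integers $N\to\infty$. Along this sequence there are nonzero real numbers $b_N\to0$ with
$$b_N^{-1}\,\zeta\circ T\circ G^N\to u\quad\mbox{uniformly on }\overline U .$$

Finally, postcompose $f_i$ with a diffeomorphism, supported near $z$, which adds $b_Nc$ to the coordinate $\zeta$ on a fixed neighborhood of $z$. It can be chosen to tend to the identity as $N\to\infty$. Near $z$ we now have $f_i(P_i)=\{\zeta>b_Nc\}$, and the condition holds for large $N$ in the sequence.
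\end{proof}

\begin{proof}[Proof of Claim B]
By Proposition~\ref{growth}.C, some point of $A$ has an iterate outside $K$ and later lands on $p$. Every nonempty open subset of $A$ covers $A$. So it contains a nonempty open set which visits the complement of $K$ and then returns to $A\cap U\cap B(p,1/j)$. Repeating this $n$ times, we find a point $z$ and times $m_k$ with the required returns, and points $y_k\notin K$ on the orbit of $z$ at times in $[m_{k-1},m_k)$. Only countably many points of $X_f$ are eventually periodic, so we can assume that the points of this orbit are distinct.

Precompose $f$ near $y_k$ with a diffeomorphism which fixes $y_k$ and has derivative $L_k$ there. The orbit of $z$ and the function $u$ do not change. The covector $\xi_k=d(u\circ f^{m_k})(z)$ is a polynomial in $L_1,\dots,L_k$. When $L_1,\dots,L_{k-1}$ are fixed and invertible, an invertible $L_k$ can give $\xi_k$ any nonzero value. So the product of the $n+1$ determinants formed from $\xi_0,\dots,\xi_n$ is a nonzero polynomial. It takes nonzero values with all $L_k$ arbitrarily close to the identity.
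\end{proof}

\section{Tame functions and webs}

Let $O$ be the domain of a smooth chart, and let $s$ be a real function defined on a subset of $O$. We call $s$ {\it tame} in this chart if there is $D$ with the following property. For every $c\in\R$ there is a nonzero polynomial of degree at most $D$ which has a zero on every path in $O$ from $\{s<c\}$ to $\{s>c\}$. Tameness is preserved by restriction.

This section contains no dynamics. Its purpose is to prove the following result.

\begin{pro}\label{web}
Let $V\subset\R^n$, $n\ge2$, and $V'\subset M'$ be nonempty open sets, where $M'$ is a manifold of dimension $n'\ge 1$. Let $h\colon R\to R'$ be a homeomorphism between dense subsets of $V$ and $V'$. Let $u_0,\dots,u_n$ be smooth functions on $V$, any $n$ of which have independent differentials at every point. Suppose that each $s_i=u_i\circ h^{-1}$ is tame in some chart defined on $V'$, which may depend on $i$.

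Then $n'=n$, and on some nonempty open subset of $V$ the map $h$ extends to a smooth diffeomorphism onto an open subset of $V'$.
\end{pro}

We first show that each $s_i$ defines a foliation on some open set.

\begin{lem}\label{one}
Let $s$ be one of the $s_i$, and work in its chart. Every nonempty open subset of $V'$ contains a nonempty open set $W$ on which $s$ extends to a continuous function $s\colon W\to I$, with $I$ an open interval, and for which the following holds. There are a monomial $\mm$, a finite-dimensional space $E$ of polynomials, and a continuous curve $c\mapsto Q_c\in\mm+E$ on $I$, of locally bounded variation, such that:
\begin{itemize}
\item[A.] In $W$ we have $dQ_c\ne0$, and the zero set of $Q_c$ is the \emph{leaf} $\{s=c\}$.
\item[B.] No nonzero element of $E$ vanishes on a nonempty open subset of a leaf.
\item[C.] The function $s$ is constant on every $C^1$ arc in $W$ which is tangent to the leaves.
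\end{itemize}
\end{lem}

\begin{proof}[Proof of the existence of the polynomials]
The function $s$ is continuous on $R'$. On any neighborhood of $z\in R'$, its values are dense in an interval around $s(z)$, because $h$ is a homeomorphism and $u_i$ is open. Define
$$\Gamma_c=\overline{\{s<c\}}\cap\overline{\{s>c\}},$$
with closures taken in $V'$. The two closures cover $V'$. We deduce:
\begin{itemize}
\item[(i)] $\Gamma_c\cap R'=\{s=c\}$.
\item[(ii)] A connected set which meets $\{s<c\}$ and $\{s>c\}$ meets $\Gamma_c$. In particular, $\Gamma_c$ disconnects every connected open set which it meets.
\item[(iii)] An open set which meets $\Gamma_c$ meets $\Gamma_{c'}$ for all $c'$ near $c$.
\item[(iv)] $\Gamma_c$ lies in the zero set of a nonzero polynomial of degree at most $D$.
\end{itemize}
For (iv), apply tameness to short segments near a point of $\Gamma_c$.

Call $(W,I)$ {\it admissible} if $W$ is a connected open subset of the given open set, and $I$ is a nonempty open interval in which the values of $s$ on $W\cap R'$ are dense. Then $\Gamma_c$ meets $W$ for all $c\in I$. The set $\{z\in W\cap R'\colon s(z)\in I\}$ is nonempty and open in $R'$, so by (i):
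\begin{itemize}
\item[(v)] No nonzero polynomial vanishes on all the sets $\Gamma_c\cap W$, $c\in I$.
\end{itemize}

List the monomials $\mm_1=1,\mm_2,\dots$ in order of nondecreasing degree. Let $k$ be minimal such that, for some admissible pair, each $\Gamma_c\cap W$, $c\in I$, lies in the zero set of a nonzero combination of $\mm_1,\dots,\mm_k$. It exists by (iv). Let $\mm=\mm_k$, and let $E$ be the span of the earlier monomials. Say that a set {\it determines} $E$ if no nonzero element of $E$ vanishes on it. Such a set contains $\dim E$ points which determine $E$, and this is an open condition on these points. By (iii) and the minimality of $k$:
\begin{itemize}
\item[(vi)] For every admissible pair, $\Gamma_c\cap W$ determines $E$ for an open dense set of $c\in I$.
\end{itemize}

Take a pair which realizes $k$, and shrink $I$ so that every $\Gamma_c\cap W$ determines $E$. Then a unique $Q_c\in\mm+E$ vanishes on $\Gamma_c\cap W$. By (iii), every limit of $Q_{c'}/\|Q_{c'}\|$ as $c'\to c$ is a multiple of $Q_c$. So $Q_c$ is continuous in $c$.

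The polynomial $Q_c$ has no repeated factor, since removing one would give an element of $E$. Hence $\{Q_c=0,\ dQ_c=0\}$ is an algebraic set of codimension at least two, and it disconnects no ball. By (ii), the {\it regular} points, where $dQ_c\ne0$, are dense in $\Gamma_c\cap W$.
\end{proof}

\begin{proof}[Proof of Claims A and B]
A regular point of $\Gamma_c\cap W$ has a neighborhood $Z=\Delta\times J\subset W$, with $\Delta$ a ball and $J$ an interval in suitable linear coordinates, with the following property. For $c'$ near $c$, the derivative of $Q_{c'}$ along $J$ does not vanish in $Z$, and its zero set in $Z$ is the graph of an analytic function $\gamma_{c'}\colon\Delta\to J$. A proper closed subset of this graph does not disconnect $Z$. So the graph equals $\Gamma_{c'}\cap Z$, by (ii) and (iii).

Fix $c\in I$. Suppose that at every regular point we had $\gamma_{c'}=\gamma_c$ for all $c'$ near $c$. Finitely many regular points determine $E$, so $Q_{c'}=Q_c$ for $c'$ near $c$, contradicting (v). Therefore, near some regular point, the graphs sweep out a set with nonempty interior. This set contains a point $z\in R'$, which is then a regular point of $\Gamma_{s(z)}$.

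Take $Z=\Delta\times J$ around this $z$, and shrink $I$ around $s(z)$ so that $(Z,I)$ is admissible and all $\gamma_c$ are defined. By (vi) we can shrink $I$ again so that every graph determines $E$. The graphs are connected and analytic, so each nonempty open subset of a graph determines $E$. This will give Claim B.

By (ii), we have $s>c$ on one side of the graph of $\gamma_c$ and $s<c$ on the other. The side is locally constant in $c$, so we may assume that $s>c$ above the graph. Then $\gamma_c(a)$ is nondecreasing in $c$ for each $a\in\Delta$.

Let $e=\dim E$. Inside any open box $\Delta'\times I'\subset\Delta\times I$ we can find nonempty open sets $\Delta_1,\dots,\Delta_e\subset\Delta'$ and an interval $I''\subset I'$ such that
\begin{equation}\label{points}
\{(a_l,\gamma_c(a_l))\}_{1\le l\le e}\mbox{ determines }E\quad\mbox{for all }a_l\in\Delta_l,\ c\in I''.
\end{equation}
The interval $I''$ can be taken around any point of $I'$. By Cramer's rule, $Q_c$ is a smooth function of the monotone functions $\gamma_c(a_l)$. So it has locally bounded variation.

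We claim that, on some box, $\gamma_c(a)$ is strictly increasing in $c$. Otherwise we can choose successively $a_l\in\Delta_l$ and nested intervals in $I''$ on which $\gamma_c(a_l)$ is constant. On the last interval $Q_c$ is constant by (\ref{points}), contradicting (v).

On such a box, $(a,c)\mapsto(a,\gamma_c(a))$ is a homeomorphism onto an open set $W$. By (i), the coordinate $c$ extends $s$ to $W$. Claims A and B hold for this box and for every smaller one.
\end{proof}

\begin{proof}[Proof of Claim C]
Suppose that Claim C fails in every smaller box. With $\Delta_l$ and $I''$ as in (\ref{points}), choose successively arcs $\alpha_l$ over $\Delta_l$, tangent to the leaves, such that the sets $s(\alpha_l)\subset I''$ are nested nontrivial intervals. The curve $c\mapsto Q_c$ is injective and locally rectifiable. Composing $s$ with a homeomorphism for the purpose of this argument, we may assume that $c$ is arc length. Then the derivative $\dot Q_c\in E$ exists and is nonzero for almost every $c$.

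Take such a $c$ in the smallest interval. By (\ref{points}) there are $l$ and $\tau$ with $s(\alpha_l(\tau))=c$ and $\dot Q_c(\alpha_l(\tau))\ne0$. Let $\tau'\to\tau$ and $c'=s(\alpha_l(\tau'))$. Since the arc is tangent to the leaf,
$$0=Q_{c'}(\alpha_l(\tau'))-Q_c(\alpha_l(\tau))=(c'-c)\bigl(\dot Q_c(\alpha_l(\tau))+o(1)\bigr)+o(\tau'-\tau).$$
So $s\circ\alpha_l$ has derivative zero at $\tau$. But the values which a function of one variable takes at points where its derivative exists and vanishes form a null set. We have shown that $e$ such sets cover almost all of an interval, which is a contradiction.
\end{proof}

We now prove Proposition~\ref{web}. Shrinking $V$ and $V'$ together, we assume that any $n$ of the $u_i$ are coordinates on $V$. Applying Lemma~\ref{one} successively to $s_0,\dots,s_n$, we get an open set $W$ on which all its conclusions hold, with spaces $E_i$ and curves $Q^i_c$. We regard their elements as smooth functions on $W$. The covector fields
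$$\vartheta_i(z)=dQ^i_{s_i(z)}(z)$$
are continuous and do not vanish.

\begin{proof}[Proof that $n'=n$ and that $h$ extends continuously]
Let $k$ be the maximal rank of $\vartheta_1,\dots,\vartheta_n$ on $W$. After shrinking $W$ and relabelling, $\vartheta_1,\dots,\vartheta_k$ are everywhere independent and span the other $\vartheta_i$, $1\le i\le n$.

Fix $z\in W\cap R'$. The intersection of the leaves of $s_1,\dots,s_k$ through $z$ is a submanifold of dimension $n'-k$, tangent to the leaves of all of $s_1,\dots,s_n$. By Claim C, these functions are constant on it near $z$. On the other hand, they separate $z$ from every other point of $W$. Indeed, suppose that they take the same values at $z'$, and let $z_j\in R'$ tend to $z'$. Then $h^{-1}(z_j)\to h^{-1}(z)$, so $z_j\to z$. We conclude that $n'=k$.

Use the coordinates $x_i=u_i$, $1\le i\le n$, on $V$. By the implicit function theorem, for $x\in R$ near $h^{-1}(z)$,
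\begin{equation}\label{Phi}
h(x)=\Phi(Q^1_{x_1},\dots,Q^k_{x_k}),
\end{equation}
where $\Phi(Q^1,\dots,Q^k)$ is the common zero of $Q^1,\dots,Q^k$ near $z$, a smooth function of their coefficients. If $k<n$, the relation $x_n=s_n(h(x))$ would confine the dense set $R$ locally to the graph of a continuous function. So $k=n=n'$.

Repeating this argument for the other sets of $n$ indices, and shrinking $W$ each time, we may assume that any $n$ of the $\vartheta_i$ are everywhere independent. Formula (\ref{Phi}) extends $h$ continuously to a nonempty open set $V_0$, with values in $W$, and $s_i\circ h=u_i$ there for $0\le i\le n$. The extension is injective. By invariance of domain it is a homeomorphism onto an open set.
\end{proof}

\begin{proof}[Proof of the smoothness of the extension]
Assume that each curve $Q^i$ is $C^r$ on $u_i(V_0)$, which is true for $r=0$. Then $h$ is $C^r$ by (\ref{Phi}). We show that $Q^1$ is $C^{r+1}$ near $u_1(x^*)$, for any $x^*\in V_0$. The indices play symmetric roles, so this will prove by induction that $h$ is smooth.

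Work in a small box around $x^*$, and write $x=(x_1,x')$. Let $L_x$ denote evaluation at $h(x)$. At this point write $\vartheta_0=\sum_{i\ge1}b_i(x)\vartheta_i$. The function $b_1$ is $C^r$ and does not vanish. If $Q^1$ varies by $P\in E_1$, the first variation $v$ of $\Phi$ satisfies $\vartheta_1(v)=-L_x(P)$ and $\vartheta_i(v)=0$ for $i\ge2$. Now differentiate the identity
$$Q^0_{u_0(x)}\bigl(\Phi(Q^1_{x_1},\dots,Q^n_{x_n})\bigr)=0$$
with respect to $x_1$, using the chain rule for continuous functions of bounded variation. For each fixed $x'$ we obtain an equality of measures in $x_1$:
\begin{equation}\label{measures}
b_1(x)\,L_x(dQ^1_{x_1})=L_x(d_{x_1}Q^0_{u_0(x)}).
\end{equation}

By Claim B, the forms $L_{(x_1^*,x')}$ span the dual of $E_1$. Choose a basis among them, and place bump functions at the corresponding points $x'$, multiplied by the dual basis. This gives a smooth compactly supported function $\eta(x')\in E_1$ such that the operator
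$$\mathcal M(x_1)\colon E_1\to E_1,\qquad \mathcal M(x_1)P=\int\eta(x')\,b_1(x)\,L_x(P)\,dx',$$
is invertible for $x_1$ near $x_1^*$. It is $C^r$ in $x_1$.

Multiply (\ref{measures}) by $\chi(x_1)\eta(x')$, where $\chi$ is a test function, and integrate in $x_1$ and $x'$. The left side gives $\int\chi\,\mathcal M\,dQ^1$. On the right side, first replace $x_1$ by $t=u_0(x)$, with $x'$ fixed. Then apply Fubini's theorem, and replace $x_2$ by $x_1$, with $t,x_3,\dots,x_n$ fixed. Both substitutions are allowed, because $n\ge2$ and neither $\partial_1u_0$ nor $\partial_2u_0$ vanishes. The result is
$$\int\chi(x_1)\Bigl(\int\mathcal K(x_1,t)\,dQ^0_t\Bigr)dx_1,\qquad
\mathcal K(x_1,t)=\int\eta(x')\,L_x\,\frac{\partial_1u_0}{|\partial_2u_0|}\,dx_3\cdots dx_n .$$
Here $x$ is the point with coordinates $x_1,x_3,\dots,x_n$ and $u_0(x)=t$, and the integrand is zero if the box contains no such point. For $n=2$ there is no integration in the formula for $\mathcal K$.

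Since $\eta$ has compact support, the kernel $\mathcal K(x_1,t)\colon E_0\to E_1$ is $C^r$. Therefore the measure $dQ^1$ has the density
$$\mathcal M(x_1)^{-1}\int\mathcal K(x_1,t)\,dQ^0_t,$$
which is $C^r$. This completes the induction.

The image of $h$ is open, so $h$ has a regular point by Sard's theorem. It is a diffeomorphism near this point, and Proposition~\ref{web} is proved.
\end{proof}

\section{Isomorphisms of subshifts}

Let $g$ be a second piecewise expanding map, with pieces $P'_a$ and phase space $X'\subset M'$. An {\it isomorphism} is a homeomorphism $H\colon\Omega_f\to\Omega_g$ which commutes with the shifts. It induces a correspondence between the phase spaces, as follows. Set
$$R=\{x\in X_f\colon\ H(\kappa_f(x))\in\kappa_g(X_g)\},\qquad h=\pi_g\circ H\circ\kappa_f\mbox{ on }R .$$
By Baire's theorem in $\Omega_g$, the map $h$ is a homeomorphism from the dense $G_\delta$ subset $R$ of $X$ onto a dense $G_\delta$ subset $R'$ of $X'$. We have $f(R)\subset R$ and $h\circ f=g\circ h$.

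\begin{thm}[Symbolic rigidity]\label{main}
Let $n\ge2$, and let $f$ belong to the residual set $\RR\subset\EE(\PP)$. Let $g$ be any piecewise expanding map on any manifold $M'$, and let $H\colon\Omega_f\to\Omega_g$ be an isomorphism. Then:
\begin{itemize}
\item[A.] We have $\dim M'=n$, and $H$ is induced by a smooth diffeomorphism $\bar h\colon Y\to Y'$ between open dense subsets of $X$ and $X'$, in the sense that $\bar h=h$ on $R\cap Y$. In particular $\bar h\circ f=g\circ\bar h$ wherever both sides are defined.
\item[B.] The set $Y$ has full volume in $X$. The map $\bar h$ sends every absolutely continuous invariant probability of $f$ to an absolutely continuous invariant probability of $g$, with the same entropy and the same Lyapunov exponents.
\end{itemize}
\end{thm}

We shall use the Poincar\'e--Dulac--Sternberg theorem \cite{St}: if $B$ is a germ of smooth diffeomorphism fixing $0$, and all eigenvalues of $DB(0)$ have modulus less than one, then in suitable smooth coordinates $B$ is a polynomial map which commutes with the semisimple part of $DB(0)$. The iterates of $B$ commute with this linear map too. So each of their monomials corresponds to a relation $\beta_j=\beta_1^{k_1}\cdots\beta_{n'}^{k_{n'}}$ among the eigenvalues. Hence all the iterates of $B$ have degree at most some $d_0$.

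\begin{lem}\label{tame}
Let $p$ be a periodic point in a core of $f$, with $U$, $G$, $u$ as in Proposition~\ref{generic}. There are a neighborhood $U_1\subset U$ of $p$ and a chart of $M'$, with domain $O\supset h(R\cap U_1)$, in which the function $s=u\circ h^{-1}$ on $h(R\cap U_1)$ is tame.
\end{lem}

\begin{proof}
Write $\kappa_f(p)=w^\infty$. Then $H(w^\infty)=(w')^\infty$ for a word $w'$ with $|w'|=|w|$. The point $p'=\pi_g((w')^\infty)$ may lie on the boundary of a piece, but in any case $B=g_{w'}^{-1}$ is a smooth contraction near $p'$ which fixes $p'$. Take normal coordinates for $B$, centered at $p'$. Let $O$ be a small ball for an adapted norm, so that $|B(z)|\le\theta_1|z|$ on $O$ with $\theta_1<1$.

By uniform continuity there is $b$ such that the first letter of $H(\omega)$ depends only on the first $b$ letters of $\omega$. Choose $U_1$ inside the cylinder of length $b$ which contains $p$. Since $\pi_g\circ H\circ\kappa_f$ is continuous at $p$, we can also require $h(R\cap U_1)\subset O$.

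We first describe the sets $f_i(P_i)$ symbolically. Let $[i]\subset\Omega_f$ be the set of sequences starting with $i$, and let $C_i=\sigma([i])$, a closed set. For $y\in X_f$,
\begin{equation}\label{side}
y\in f_i(P_i)\ \Longrightarrow\ \kappa_f(y)\in C_i\ \Longrightarrow\ y\in f_i(\overline P_i).
\end{equation}
The set $H([i])$ is open and closed, so it consists of the sequences in $\Omega_g$ which begin with one of finitely many words $a=a_0a_1\dots a_l$. Let $O_i$ be the union of the corresponding open sets $g_{a_0}(P'_a)$. For $\omega\in\Omega_f$,
\begin{equation}\label{side2}
\omega\in C_i\ \Longrightarrow\ \pi_g(H(\omega))\in\overline O_i,\qquad
\omega\notin C_i\ \Longrightarrow\ \pi_g(H(\omega))\notin O_i .
\end{equation}
The first implication follows from $H(C_i)=\sigma(H([i]))$. For the second, approximate $H(\omega)$ by itineraries of points of $X_g$. They are eventually outside the closed set $H(C_i)$, so these points are outside $O_i$.

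The boundaries of the $O_i$ are covered by finitely many compact sets $Z$, each of which lies in the zero set of a smooth function $\zeta$ on $M'$ with $d\zeta\ne0$ on $Z$. We fix these pairs $(Z,\zeta)$.

Let $c$ be rational. For each $j$, take $i$, $m$, $N$ and $T=f_v^{-1}$ from Proposition~\ref{generic}.A. If $x\in R\cap U_1$, the point $y=T(G^N(x))$ has itinerary $v\,w^N\kappa_f(x)$. By the choice of $U_1$,
$$H(\kappa_f(y))=v'\,(w')^N\,H(\kappa_f(x)),$$
where the word $v'$ of length $m$ is given by $H(vw^\infty)=v'(w')^\infty$. The map $T'=g_{v'}^{-1}$ is defined on $O$, and
$$\pi_g(H(\kappa_f(y)))=T'(B^N(h(x))).$$
Together with (\ref{side}) and (\ref{side2}), this shows that every path in $O$ from $\{s<c\}$ to $\{s>c\}$ meets
$$\Sigma_j=\{z\in O\colon\ T'(B^N(z))\in\partial O_i\}$$
for all sufficiently large $j$.

We now show that $\Sigma_j$ is almost algebraic. Consider a pair $(Z,\zeta)$ such that $Z$ meets $T'(B^N(O))$, and let $\psi=\zeta\circ T'$. For large $j$ the point $T'(p')$ is very close to $Z$, so $|d\psi(0)|\ge C^{-m-1}$. Let $\beta=\|DB(0)^{-1}\|^{-1}$, and fix $r\ge 1$ with $\theta_1^{r+1}<\beta$. Let $\psi_r$ be the Taylor polynomial of order $r$ of $\psi$ at $0$, and set $P=\psi_r\circ B^N$. This polynomial has degree at most $rd_0$. Looking at its linear part, and using Taylor's formula, we get
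$$\|P\|\ge C^{-m-1}\beta^N,\qquad \sup_O|P-\psi\circ B^N|\le C^{m+1}\theta_1^{(r+1)N},$$
with a larger constant $C$ independent of $j$. Since $N\ge j(m+1)$, the polynomial $P/\|P\|$ tends to zero uniformly on the zero set of $\psi\circ B^N$ in $O$, as $j\to\infty$.

Multiply these normalized polynomials over all such pairs. The product has degree at most some $D$, independent of $j$ and $c$. Its norm is bounded away from zero and infinity, and it tends to zero uniformly on $\Sigma_j$. Any limit of these products is a nonzero polynomial with a zero on every path from $\{s<c\}$ to $\{s>c\}$.

For irrational $c$, take a limit of the normalized polynomials obtained for a sequence of rationals tending to $c$.
\end{proof}

Let $Y\subset\intt X$ be the set of points near which $h$ agrees on $R$ with a smooth diffeomorphism onto an open subset of $M'$. Since $R$ is dense, these extensions fit together into a local diffeomorphism $\bar h\colon Y\to X'$. It is injective. Indeed, if it mapped two disjoint open sets diffeomorphically onto the same set, the images of their intersections with $R$ would be disjoint residual subsets of that set.

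\begin{proof}[Proof of Claim A of Theorem~\ref{main}]
Let $A$ be a core, and let $p\in A$ be periodic. Take $U_1\subset A$ as in Lemma~\ref{tame}. By Proposition~\ref{generic}.B there are $z$ and $m_0,\dots,m_n$ such that $f^{m_k}(z)\in U_1$, and such that any $n$ of the functions $u_k=u\circ f^{m_k}$ are coordinates near $z$. These conditions are open, so we may assume $z\in R$.

Each $g^{m_k}$ is a diffeomorphism near $h(z)$, and there
$$u_k\circ h^{-1}=(u\circ h^{-1})\circ g^{m_k}.$$
So $u_k\circ h^{-1}$ is tame in the chart obtained by composing the chart of Lemma~\ref{tame} with $g^{m_k}$. As $h$ is a homeomorphism, we can choose arbitrarily small open sets $V\ni z$ and $V'\ni h(z)$ with $h(R\cap V)=R'\cap V'$. Proposition~\ref{web} gives $\dim M'=n$ and $Y\cap A\ne\emptyset$.

Next observe that
\begin{equation}\label{back}
x\in X_f\mbox{ and }f(x)\in Y\ \Longrightarrow\ x\in Y .
\end{equation}
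Indeed, the first letter $a$ of $H\circ\kappa_f$ is constant near $x$, so $h=g_a^{-1}\circ\bar h\circ f$ on $R$ near $x$.

Every nonempty open set covers a core, by Proposition~\ref{growth}.B. With (\ref{back}) this shows that $Y$ is dense. Then $h(R\cap Y)$ is dense in $R'$, so $Y'=\bar h(Y)$ is dense in $X'$. The conjugacy equation extends from $R$ by continuity.
\end{proof}

\begin{proof}[Proof of Claim B of Theorem~\ref{main}]
Since $Y$ is open and dense, its intersections with the balls of radius $\delta$ in $X$ have volume bounded below. By Proposition~\ref{growth}.A, bounded distortion and (\ref{back}), the set $Y$ fills a fixed proportion of every small ball in $X$. So $X\setminus Y$ has no density point in $\intt X$, and has measure zero.

Thus $\bar h$ is a measurable isomorphism between any absolutely continuous invariant probability of $f$ and its image, which is absolutely continuous and invariant under $g$. The derivative $D\bar h$ conjugates the derivative cocycles. Almost every orbit returns infinitely often to some compact subset of $Y$, on which $D\bar h$ and its inverse are bounded. So the Lyapunov exponents agree.
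\end{proof}

\section{Topological classes and deformations}

A {\it topological conjugacy} from $f$ to $g$ is a homeomorphism $X\to X'$ which maps pieces onto pieces and conjugates the two maps on them. After relabelling the pieces, it gives $\Omega_g=\Omega_f$, and it agrees on $R$ with the map $h$ induced by the identity of this subshift. In this situation we can say where $h$ is smooth.

We call $f$ {\it exact} if $X=M$ and $\bigcup_{m\ge0}f^m(V)=M$ for every nonempty open set $V$.

\begin{thm}\label{same}
Let $n\ge2$ and $f\in\RR$. Let $g$ be a piecewise expanding map with $\Omega_g=\Omega_f$, and apply Theorem~\ref{main} to the identity.
\begin{itemize}
\item[A.] The set $Y$ contains every core of $f$ and all its forward images. If $p$ is a point of period $\nu$ in a core, then $Df^\nu(p)$ and $Dg^\nu(\bar h(p))$ are conjugate.
\item[B.] If $f$ is exact, then $\bar h$ is a smooth diffeomorphism from $M$ onto $M'$, and it is a conjugacy from $f$ to $g$.
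\end{itemize}
\end{thm}

\begin{proof}[Proof of Claim A]
The open set $\bar h(Y\cap P_i)$ lies in the closure of $P'_i$, and hence in $P'_i$. Let $x\in Y\cap P_i$. Near $f(x)$, the diffeomorphism $g_i\circ\bar h\circ f_i^{-1}$ agrees with $h$ on the dense set $f(R\cap P_i)$, and hence on $R$. So $f(x)\in Y$. Every core $A$ is covered by $A\cap Y$, so $Y$ contains $A$ and its images. The last assertion follows by differentiating $\bar h\circ f^\nu=g^\nu\circ\bar h$ at $p$.
\end{proof}

\begin{proof}[Proof of Claim B]
We have just seen that $Y$ is forward invariant, so $Y=M$. The image of $\bar h$ is open and compact, so it is $M'$. Since $\bar h(P_i)\subset P'_i$ for all $i$, and $\bar h(\partial\PP)$ is nowhere dense, $\bar h$ maps $\overline P_i$ onto the closure of $P'_i$, and hence $P_i$ onto $P'_i$.
\end{proof}

There are open sets of exact maps. For instance, let $k\ge10n$ be an integer, and cut the torus $\R^n/\mathbb Z^n$ into cubes of side $1/L$, with $L$ large and prime to $k$. Let $f$ be close to $x\mapsto kx$. A ball of radius $\rho\le1/(2L)$ contains a ball of radius $\rho/(1+\sqrt n)$ lying in one cube, and so it covers a ball of radius $4\sqrt n\rho$. Hence some image of any nonempty open set contains a closed cube. The image of the cube with index $j\in(\mathbb Z/L\mathbb Z)^n$ contains the closed cubes with indices in $kj+\{1,2\}^n$. As $k$ is invertible modulo $L$, every cube is eventually reached.

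We finish with the two consequences announced in the introduction. In both, $n\ge2$ and $f\in\RR$.

\begin{cor}[Deformations are trivial]
Let $f_t$ be a family of piecewise expanding maps with $f_0=f$, and let $h_t$ be topological conjugacies from $f$ to $f_t$. Then each $h_t$ is a smooth diffeomorphism on an open dense set of full volume which contains all the cores, and on all of $M$ if $f$ is exact. If $\mathsf m$ is an absolutely continuous invariant probability of $f$, then $(h_t)_*\mathsf m$ is absolutely continuous, and its Lyapunov exponents do not depend on $t$.
\end{cor}

\begin{proof}
Apply Theorems~\ref{main} and \ref{same} to $g=f_t$. The maps $h_t$ and $\bar h$ agree on $R\cap Y$, and hence on $Y$.
\end{proof}

\begin{cor}[Infinite codimension]
For every $k$ there is a map from a neighborhood of $f$ in $\EE(\PP)$ to $\R^k$ which is smooth along smooth families, has surjective derivative at $f$, and is constant on $\{g\colon\ \Omega_g=\Omega_f\}$.
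\end{cor}

\begin{proof}
By Proposition~\ref{growth}.C, there are $k$ distinct periodic orbits which meet a core. Assign to $g$ the logarithms of the Jacobians along their continuations. These can be varied independently, by changing the derivative at one point of each orbit. If $\Omega_g=\Omega_f$, the continuation of $p$ is $\bar h(p)$, since the two points have the same itinerary. So Theorem~\ref{same}.A applies.
\end{proof}

\end{document}
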